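\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ba}{\mathbf a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\hU}{\widehat U}
\newcommand{\hJ}{\widehat J}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Fibonacci Exponents and the Golden Ratio\\ in Directed Chain Stochastic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a directed chain of $\R^d$-valued diffusions, each attracted to its neighbor through a fixed uniformly convex potential. The gaps between neighbors carry $d$ conservation laws. Nonlinear fluctuating hydrodynamics predicts that each dynamical exponent of such a system is a ratio of consecutive Fibonacci numbers or the golden ratio, selected by the third moments of the stationary law. We prove this prediction for every chain with distinct characteristic speeds in which no mode is coupled to itself. Along the characteristic of a mode with predicted exponent $z$, the variance of the position is $t^{1/z+o(1)}$. All the values $z=2,\frac32,\frac53,\frac85,\dots$ occur, and an explicit planar chain has variance $t^{(\sqrt5-1)/2+o(1)}$. The proof needs no small parameter, monotonicity or exact solvability.
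\end{abstract}

\noindent{\it Key Words and Phrases:} Interacting diffusions, directed chain, nonlinear fluctuating hydrodynamics, superdiffusion, Fibonacci universality classes, resolvent method.

\smallskip
\noindent{\it AMS 2020 Subject Classifications:} Primary 60K35; secondary 60H10, 82C22.

\section{Introduction}

Place a particle $X_{t,x}\in\R^d$ at each vertex $x\in\Z$, and let it be pulled toward the particle at the next vertex:
\begin{equation}\label{chain}
\dd X_{t,x}=\nabla V(X_{t,x+1}-X_{t,x})\,\dd t+\dd W_{t,x};\qquad t\ge0,\ x\in\Z .
\end{equation}
Here $V$ is uniformly convex and the $W_{\cdot,x}$ are independent standard Brownian motions. This is the directed chain of Detering, Fouque \& Ichiba (2020), with vector-valued particles and no mean-field term.

Those authors asked what distinguishes a large chain from a large mean-field system, and they gave an answer for $d=1$ and $V(u)=u^2/2$. Started from zero, a particle of the chain has variance of order $\sqrt t$, while any positive amount of mean-field attraction keeps the variance bounded. Behind this dichotomy is a conservation law: in the pure chain, a sum of consecutive gaps $X_{t,x+1}-X_{t,x}$ changes only through its two ends. The exponent $1/2$, however, comes from a Gaussian computation.

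\medskip
\noindent{\bf Questions.} Which exponents replace $1/2$ when the interaction is nonlinear? Can they be read off from $V$?
\medskip

Physics has a precise conjectural answer for one-dimensional systems with several conservation laws. The conserved quantities split into modes $a=1,\dots,d$, which travel at different speeds. Let $I_a$ be the set of modes whose square appears in the current of mode $a$. Then mode $a$ should spread over a distance $t^{1/z_a}$ in time $t$, where
\begin{equation}\label{rule}
z_a=\begin{cases}2&\text{if } I_a=\emptyset,\\ 3/2&\text{if } a\in I_a,\\ \min_{b\in I_a}(1+1/z_b)&\text{otherwise.}\end{cases}
\end{equation}
This rule was derived by mode-coupling arguments by Popkov, Schadschneider, Schmidt \& Sch\"utz (2015), following van Beijeren (2012), Spohn (2014) and Spohn \& Stoltz (2015). Its second line is the Kardar--Parisi--Zhang (KPZ) exponent. Its third line generates the ratios $3/2,5/3,8/5,\dots$ and their limit $\varphi=(1+\sqrt5)/2$.

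We prove (\ref{rule}) for the stationary chain (\ref{chain}), for every $d$, whenever the speeds are distinct and no mode is self-coupled. This class realizes every exponent of the family. To our knowledge, the golden exponent has not been established before in any microscopic model. Remark \ref{earlier} discusses earlier work.

The mechanism is as follows. A wave of type $a$ and wave number $k$ emits pairs of waves of type $b\in I_a$, with wave numbers near $\pm q$. Since the speeds differ, the pair and its parent dephase at rate $k$. The pair absorbs the parent efficiently when its own relaxation rate $q^{z_b}$ is of order $k$. This damps the parent at rate $k^2\cdot q/k=k^{1+1/z_b}$. The scale $q=k^{1/z_b}$ is much larger than $k$, so an error in the exponent at scale $q$ becomes a smaller error at scale $k$. We turn this observation into an induction on estimates for correlations of all orders.

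Section \ref{sec:model} states the result and gives examples. In section \ref{sec:hier} we derive an approximate hierarchy of equations for the correlations of the resolvent. Section \ref{sec:scales} contains the induction, and section \ref{sec:var} deduces the growth of the variance. The appendix treats the infinite-volume limit and a variance formula.

\section{Stationary directed chain and its exponents}\label{sec:model}

Let $V:\R^d\to\R$ be smooth, with $c\,\mathrm{Id}\le\nabla^2V\le C\,\mathrm{Id}$ for some $c,C>0$. Normalize it so that $\nu(\dd u)=e^{-V(u)}\dd u$ is a probability measure. We start the gaps $u_x(t):=X_{t,x+1}-X_{t,x}$ from $\nu^{\otimes\Z}$, independently of the Brownian motions. They are then stationary (see the appendix). We assume that under $\nu$
\begin{equation}\label{cov}
\E[u^a]=0,\qquad \E[u^au^b]=\delta_{ab}/v_a,\qquad v_1,\dots,v_d\ \text{ are distinct}.
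\end{equation}
Only distinctness is a restriction. The rest is arranged by subtracting a linear function of $x$ from $X_{t,x}$ and rotating $\R^d$. The tilted invariant laws, proportional to $e^{\theta\cdot u-V(u)}$, are covered by also subtracting $\theta t$. Mode $a$ is the $a$-th coordinate of the gaps, and it travels toward smaller labels at speed $v_a$.

The couplings between the modes are given by the third moments. We set
\[
\kappa_{abc}:=\E[u^au^bu^c],\qquad I_a:=\{b:\kappa_{abb}\neq0\},
\]
and we assume that no mode is self-coupled:
\begin{equation}\label{noself}
\kappa_{aaa}=0;\qquad a=1,\dots,d .
\end{equation}
The other third moments are arbitrary. The right side of (\ref{rule}) is a contraction of $[3/2,2]^d$ in the maximum norm, and $(z_1,\dots,z_d)$ denotes its fixed point. Finally, we define the structure function and its Laplace transform in the moving frame by
\begin{equation}\label{defS}
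S_a(k,t):=v_a\sum_{x}e^{-\ii kx}\,\E[u^a_x(t)u^a_0(0)],\qquad
m_a(k,\lambda):=\int_0^\infty e^{-(\lambda+\ii v_ak)t}S_a(k,t)\,\dd t .
\end{equation}

\begin{thm}\label{main}
Assume $(\ref{cov})$ and $(\ref{noself})$. Then for every mode $a$,
\begin{equation}\label{mainvar}
\Var\big(X^a_{t,-\lfloor v_at\rfloor}-X^a_{0,0}\big)=t^{1/z_a+o(1)}\qquad\text{as } t\to\infty .
\end{equation}
Moreover, for each $\varepsilon>0$ there is $C_\varepsilon$ such that, for $|k|\le\pi$ and $0<\lambda\le\min(1,|k|)$,
\begin{equation}\label{mainres}
|m_a(k,\lambda)|\le C_\varepsilon\lambda^{-\varepsilon}|k|^{-z_a},\qquad
1-\lambda\re m_a(k,\lambda)\le C_\varepsilon\lambda^{-1-\varepsilon}|k|^{z_a}.
\end{equation}
\end{thm}

The bounds (\ref{mainres}) identify $z_a$ as the dynamical exponent. Indeed, take $\lambda=|k|^\gamma$ and let $k\to0$. Then the time average $\lambda m_a$ of the correlation tends to $1$ if $1\le\gamma<z_a$, and to $0$ if $\gamma>z_a$. The proof is completed in section \ref{sec:var}.

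\begin{remark}[A golden chain]\label{golden}
Let $d=2$, $v_1=1$, $v_2=2$ and $c_a=e^{-1/(2v_a)}$. Writing $u=(y_1,y_2)$, take, up to an additive constant,
\[
V(u)=\tfrac12y_1^2+y_2^2-\log\Big(1+\epsilon\,(\cos y_2-c_2)\sin y_1+\epsilon\,(\cos y_1-c_1)\sin y_2\Big),
\]
where $\epsilon\ne0$ is fixed and small enough for uniform convexity. The two coordinates are uncorrelated, and each is a centered Gaussian variable. Hence (\ref{cov}) and (\ref{noself}) hold. Also $\kappa_{122}=-\epsilon c_1c_2/4$ and $\kappa_{211}=-\epsilon c_1c_2/2$. Thus $z_1=z_2=\varphi$, and both variances in (\ref{mainvar}) are $t^{(\sqrt5-1)/2+o(1)}$. \hfill$\square$
\end{remark}

\begin{remark}[All exponents occur]
Let $\gamma$ be the centered Gaussian law with the covariance (\ref{cov}). The linear map that sends $\rho\in C_c^\infty(\R^d)$ to the moments of $\rho\,\dd\gamma$ of order at most three is onto. So every sufficiently small symmetric tensor is the tensor $\kappa$ of an admissible $\nu=(1+\rho)\gamma$. Table \ref{tab} lists some of the resulting cases. \hfill$\square$
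\end{remark}

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Couplings & Exponents $z_a$ & Variance, up to $t^{o(1)}$\\ \hline\hline
every $I_a$ empty & $2$ & $t^{1/2}$\\ \hline
$I_1=\emptyset$, $I_{a+1}=\{a\}$ & $2,\ 3/2,\ 5/3,\ 8/5,\dots$ & $t^{1/2},\ t^{2/3},\ t^{3/5},\ t^{5/8},\dots$\\ \hline
no $I_a$ empty & $(1+\sqrt5)/2$ & $t^{(\sqrt5-1)/2}$\\ \hline
\end{tabular}
\caption{Some of the behaviors covered by Theorem \ref{main}.}\label{tab}
\end{table}

\begin{remark}[Earlier work]\label{earlier}
For scalar chains, Landon, Noack \& Sosoe (2023) proved the KPZ exponent for a class of potentials that contains the O'Connell--Yor model. With several conservation laws, the step from $2$ to $3/2$ in (\ref{rule}) was proved, together with the scaling limit, for harmonic chains with conservative noise by Jara, Komorowski \& Olla (2015) and by Bernardin, Gon\c calves \& Jara (2016). In those models the second moments obey closed equations. For an anharmonic model, Bernardin \& Gon\c calves (2014) obtained superdiffusive bounds with non-matching exponents. Other results on multi-species systems concern Ornstein--Uhlenbeck and Burgers limits under a tuned asymmetry; see Bernardin, Funaki \& Sethuraman (2021) and Cannizzaro, Cardoso, Gr\"afner \& Occelli (2026).

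The use of a hierarchy for the resolvent to prove superdiffusivity is due to Landim, Quastel, Salmhofer \& Yau (2004). Yau (2004) iterated it to find a logarithmic exponent in dimension two; recent results at that dimension are in Cannizzaro, Klose \& Moulard (2026) and Moulard (2026). We borrow the idea of improving an exponent one degree at a time. What we iterate is different: a pair of bounds on the correlations of the exact resolvent, localized by wave number and by distance from resonance. Lemma \ref{kernels}(c) is a form of the second-order Boltzmann--Gibbs principle of Gon\c calves \& Jara (2014). \hfill$\square$
\end{remark}

\begin{remark}[Scope]
We do not treat self-coupled modes, for which the separation of scales is absent. We do not remove the factor $t^{o(1)}$, and we do not prove the predicted stable-law shape of $S_a$. \hfill$\square$
\end{remark}

\section{A hierarchy for the resolvent}\label{sec:hier}

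We work with the gap process on a circle $\Z_N$, with estimates uniform in $N$. Expectations and norms of functions of the gaps refer to $\nu^{\otimes N}$. Let $\partial_x$ be the gradient in $u_x$, and let $\partial_x^*=-\partial_x+\nabla V(u_x)$ be its adjoint. The generator is
\begin{equation}\label{gen}
L=\sum_x(\partial^*_{x+1}-\partial^*_x)\cdot\partial_x .
\end{equation}
Hence $\nu^{\otimes N}$ is invariant, and $L^*$ generates the mirror image of the chain. For a function $U$, put $Z_x:=(\partial_{x+1}-\partial_x)U$ and $\cD(U):=\frac12\sum_x\|Z_x\|^2$. Let $\mathcal H$ be the closure of $C_c^\infty$ for $\|U\|^2+\cD(U)$. Then
\begin{equation}\label{weak}
\E[U\,L\Phi]=\sum_x\E[Z_x\cdot\partial_x\Phi]\qquad\text{for }U\in\mathcal H\text{ and polynomials }\Phi .
\end{equation}
Since the drift is Lipschitz, $C_c^\infty$ is a core for $L^*$ (Ethier \& Kurtz (1986), Theorem 8.2.5). So the domain of $L^*$ lies in $\mathcal H$, and $-\re\E[\overline U L^*U]=\cD(U)$ on it.

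Fix a mode $o$, a number $0<\lambda\le1$ with $2\pi/N\le\lambda^2$, and a multiple $k\in(0,\pi]$ of $2\pi/N$. Define
\[
g:=\sqrt{v_o/N}\sum_xe^{\ii kx}u_x^o,\qquad \zeta:=\lambda+\ii v_ok,\qquad F:=(\zeta-L^*)^{-1}g,\qquad m:=\E[\overline gF].
\]
Then $\|g\|=1$, and $m$ is the analogue of $m_o(k,\lambda)$ on the circle. Put $\Delta:=1-\lambda\re m$. The identity $\lambda\|F\|^2+\cD(F)=\re m$ gives
\begin{equation}\label{energy}
\cN_0^2:=\lambda\|F-mg\|^2+\cD(F)=\re m-\lambda|m|^2\le\min\big(|m|,\ \Delta/\lambda\big).
\end{equation}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. We write $A\prec B$ if $A\le C_\varepsilon\lambda^{-\varepsilon}B$ for every $\varepsilon>0$. Constants may depend on $V$ and on the correlation under consideration, including its order. They never depend on $N$, $k$, $\lambda$ or the scales $s,\mu,\delta$ below. All scales are at least $\lambda^2$, so sums over dyadic scales are absorbed by $\prec$.

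\subsection{Correlation kernels}

Let $\psi=(\psi_1,\dots,\psi_n)$ be centered functions in $L^2(\nu)$. For $\mathbf x\in\Z_N^n$ with distinct entries, define the \emph{kernel}
\[
U[\psi](\mathbf x):=\E[U\,\Pi_{\mathbf x}],\qquad \Pi_{\mathbf x}:=\prod_{j=1}^n\psi_j(u_{x_j}).
\]
We extend it to all $\mathbf x$ by pushing $x_1,\dots,x_n$, in turn, to the first site at or to the right of their position that is not yet taken. The indices $j$ are called \emph{slots}. A \emph{trace} of a kernel is its restriction to a diagonal $x_j=x_l$. We write $T_j$ for the restriction of a kernel with $n+1$ slots to $x_{n+1}=x_j$.

The Fourier transform is $\widehat K(p)=\sum_{\mathbf x}K(\mathbf x)e^{-\ii p\cdot\mathbf x}$. The momenta $p_j$ lie in $(-\pi,\pi]\cap(2\pi/N)\Z$, and $|p|:=\max_j|p_j|$. We let $\dd p$ be the uniform probability measure, and we write $\|\cdot\|_{\cE}$ for the norm of $L^2(\cE,\dd p)$. In particular,
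\begin{equation}\label{trace}
\widehat{T_jK}(p)=\int\widehat K(p-qe_j,q)\,\dd q .
\end{equation}

A function in $L^2(\nu)$ is called \emph{nonlinear} if it is orthogonal to all affine functions. By integration by parts, $w^a:=\partial_aV-v_au^a$ is nonlinear. For a \emph{word} $\ba=(a_1,\dots,a_n)$ of modes, set
\[
U_\ba:=U[u^{a_1},\dots,u^{a_n}],\qquad J_j=J_{\ba,j}:=U[u^{a_1},\dots,w^{a_j},\dots,u^{a_n}].
\]
The word $\ba[j;b]$ is obtained by replacing $a_j$ with $b$, and $\ba[j;b,c]$ by then appending $c$.

\begin{lm}\label{kernels}
Let $U\in\mathcal H$ satisfy $\cD(U)+\lambda\,\mathrm{dist}(U,\mathbb Cg)^2\lesssim\cN^2$. Write $O(\cN)$ for a function whose $\ell^2$ norm is $\lesssim\cN$.
\begin{enumerate}
\item[(a)] If $\mathbf x'$ and $\mathbf x''$ are functions of $\mathbf x$ within bounded distance of $\mathbf x$, then $U[\psi](\mathbf x')-U[\psi](\mathbf x'')=O(\cN)$. In particular, every kernel $K$ satisfies $\|\,|p|\widehat K\|\lesssim\cN$.
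\item[(b)] If $K$ is a trace of a kernel, or a kernel with a nonlinear entry, then
\[
\big\|(|p|+\sqrt\lambda)^{1/2}\widehat K\big\|\lesssim\cN .
\]
\item[(c)] There are constants $G^a_{bc}$, with $G^a_{bb}=-\frac12v_av_b^2\kappa_{abb}$, such that
\[
\Big\|J_{\ba,j}-\sum_{b,c}G^{a_j}_{bc}\,T_jU_{\ba[j;b,c]}\Big\|_{\ell^2}\prec\cN .
\]
\end{enumerate}
\end{lm}

\begin{proof}
Products $\Pi_{\mathbf x}$ over different sets of sites are orthogonal. By Bessel's inequality, $\sum_{\mathbf x}|\E[Y\Pi_{\mathbf x}]|^2\lesssim\|Y\|^2$ for every $Y$. In particular,
\begin{equation}\label{bessel}
\sum_y\sum_{\mathbf x}\big|\E[Z_y\Pi_{\mathbf x}]\big|^2\lesssim\cN^2 ,
\end{equation}
also for the empty product. So in $\E[U\partial_y^*\Pi_{\mathbf x}]$ we may move $y$ by a bounded distance, at a cost $O(\cN)$.

(a) Let $\sigma_y$ exchange $u_y$ and $u_{y+1}$. Given $u_y+u_{y+1}$, the law of $u_y$ is uniformly log-concave. Its Poincar\'e inequality (Brascamp \& Lieb (1976)) yields $\|U\circ\sigma_y-U\|\lesssim\|Z_y\|$. We may assume that $\mathbf x'$ and $\mathbf x''$ each have distinct entries. They are then joined by a bounded number of adjacent transpositions near $\mathbf x$. Each transposition changes the kernel by a term $\E[(U\circ\sigma_y-U)\Pi_{\mathbf y}]$, and each pair $(y,\mathbf y)$ is used for boundedly many $\mathbf x$. Bessel's inequality gives the first claim. Applied to discrete gradients, it gives the second.

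(b) For a kernel $K$ with at least two slots, the products $\Pi_{\mathbf x}$ are orthogonal to $g$. Together with (a), this gives $\|(\lambda+|p|^2)^{1/2}\widehat K\|\lesssim\cN$. We apply the Cauchy--Schwarz inequality in (\ref{trace}), using
\[
\int\frac{\dd q}{\lambda+|p|^2+q^2}\lesssim\frac1{|p|+\sqrt\lambda},\qquad
\iint\frac{\dd q\,\dd q'}{\lambda+q^2+q'^2}\lesssim\log\frac e\lambda .
\]
The first bound proves (b) for traces. The second shows that a double trace has norm $\prec\cN$.

Now let $\psi_j$ be nonlinear. By the Poincar\'e inequality for $\nu$ and the Riesz theorem, there is $\tau\in L^2(\nu;\R^d)$ with $\E[\psi_jh]=\E[\tau\cdot\nabla h]$ for all $h\in H^1(\nu)$. It is centered, because $\E[\tau_c]=\E[\psi_ju^c]=0$. We write $\psi_j(u_{x_j})=\partial^*_{x_j}\cdot\tau(u_{x_j})$ and move $\partial^*$ to a nearby unoccupied site, where it acts as multiplication by $\nabla V$. By (\ref{bessel}),
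\begin{equation}\label{stein}
U[\psi]=\sum_cT_j\,U[\psi_1,\dots,\tau_c,\dots,\psi_n,\partial_cV]+O(\cN),
\end{equation}
with $\tau_c$ in slot $j$. This proves the rest of (b).

(c) By (\ref{stein}), the trace of a kernel with a nonlinear entry is a sum of double traces plus $O(\cN)$. So it has norm $\prec\cN$. In (\ref{stein}) for $\psi_j=w^a$, we may therefore replace $\tau_c$ and $\partial_cV$ by their linear parts. This gives (c) with $G^a_{bc}=v_bv_c\E[\tau_cu^b]$. Finally, $2\E[\tau_bu^b]=\E[w^a(u^b)^2]=-v_a\kappa_{abb}$.
\end{proof}

\subsection{The equations}

From here to the end of section \ref{sec:scales} we assume $\lambda\le k$, and we take
\[
U:=F-g/\zeta,\qquad \cN:=1+\cN_0 .
\]
Since $\cD(g)\lesssim k^2\asymp|\zeta|^2$, Lemma \ref{kernels} applies. By translation invariance, the Fourier transform of every kernel is supported on $\sum_jp_j=k$ modulo $2\pi$. On this set,
\begin{equation}\label{zeta}
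\lambda+|\zeta|\lesssim|p| .
\end{equation}
We call the one-letter word $(o)$ the \emph{root}. The distance from resonance is measured by
\[
\Omega=\Omega_\ba(p):=v_ok-\sum_jv_{a_j}p_j ,
\]
which vanishes on the support of $\hU_\ba$ when $\ba$ is the root.

For $j<l$, let $(\ba^{jl,c},p^{jl})$ be obtained from $(\ba,p)$ by giving slot $j$ the letter $c$ and the momentum $p_j+p_l$, and deleting slot $l$. We define the \emph{merging terms}
\begin{equation}\label{merge}
M_{jl}(p):=\Big(\zeta-\ii\sum_{i\ne j,l}v_{a_i}p_i\Big)\sum_cv_c\,\kappa_{ca_ja_l}\,\hU_{\ba^{jl,c}}(p^{jl}).
\end{equation}

\begin{prop}\label{hierarchy}
For every word $\ba$ other than the root and every $s\ge\lambda^2$,
\begin{equation}\label{H}
\Big\|(\lambda+\ii\Omega)\hU_\ba-\ii\sum_jp_j\hJ_j+\sum_{j<l}M_{jl}\Big\|_{\{|p|\le s\}}\lesssim s\,\cN .
\end{equation}
\end{prop}

\begin{proof}
We may assume $s\le1$, since each term has norm $\lesssim\cN$ by Lemma \ref{kernels} and (\ref{zeta}). For any $\mathbf x\in\Z_N^n$, consider the Appell polynomial
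\[
\Phi_{\mathbf x}:=\prod_{j=1}^n\frac{\partial}{\partial\theta^{a_j}_{x_j}}\ \prod_y\frac{e^{\theta_y\cdot u_y}}{\E[e^{\theta_y\cdot u_y}]}\ \bigg|_{\theta=0}.
\]
It is a product of centered polynomials, one for each occupied site. A site occupied only by slot $j$ contributes $u^{a_j}$. A site occupied exactly by $j$ and $l$ contributes $\psi_{jl}:=u^{a_j}u^{a_l}-\E[u^{a_j}u^{a_l}]$. The derivative of $\Phi_{\mathbf x}$ in $u^a_y$ is the sum of $\Phi_{\mathbf x\setminus i}$ over the slots with $(x_i,a_i)=(y,a)$.

It follows from (\ref{weak}) that $\E[gL\Phi_{\mathbf x}]=0$ unless $\ba$ is the root. Hence $\E[U(\zeta-L)\Phi_{\mathbf x}]=\zeta^{-1}\E[gL\Phi_{\mathbf x}]=0$. Using (\ref{weak}) again, we obtain the exact identity
\begin{equation}\label{exact}
\zeta\,\E[U\Phi_{\mathbf x}]=\sum_i\E\big[Z^{a_i}_{x_i}\Phi_{\mathbf x\setminus i}\big]=\sum_i\nabla_iQ_i(\mathbf x),\qquad
Q_i(\mathbf x):=\E\big[U\,(\partial^*_{x_i})^{a_i}\Phi_{\mathbf x\setminus i}\big],
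\end{equation}
where $\nabla_i$ is the forward difference in $x_i$.

Call a function \emph{negligible} if its Fourier transform has norm $\lesssim s\cN$ on $\{|p|\le s\}$. A function $\nabla_iO(\cN)$ is negligible. So is a function $O(\cN)$ supported on the set $\mathcal C$ of those $\mathbf x$ that occupy at most $n-2$ sites. Indeed, $\mathcal C$ is a finite union of diagonals of codimension two, and the transform of a function on one such diagonal is constant in two directions.

Put $K:=U_\ba$. Let $K^{jl}$ be the kernel with $\psi_{jl}$ in slot $j$ and with slot $l$ deleted. A subscript $i$ will mean that $u^{a_i}$ is replaced by $\partial_{a_i}V$. Let $\mathbf 1_{jl}$ be the indicator of $x_j=x_l$. Outside $\mathcal C$,
\[
\E[U\Phi_{\mathbf x}]=K+\sum_{j<l}\mathbf 1_{jl}(K^{jl}-K).
\]
On $\mathcal C$, both sides are finite sums of restrictions of kernels. So $\zeta$ times either side is $O(\cN)$, by (\ref{zeta}) and Lemma \ref{kernels}(a).

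Next suppose that $\mathbf x\setminus i$ occupies at least $n-2$ sites. Moving $\partial^*_{x_i}$ to an unoccupied site and using Lemma \ref{kernels}(a), we find
\[
Q_i=K_i+\sum_{j<l;\ j,l\ne i}\mathbf 1_{jl}(K_i^{jl}-K_i)+O(\cN).
\]
The remaining $\mathbf x$ form a subset of $\mathcal C$ that is invariant under changes of $x_i$. There $\nabla_i$ of either side is $O(\cN)$, by (\ref{bessel}) and Lemma \ref{kernels}(a). Thus (\ref{exact}) shows that
\begin{equation}\label{negl}
\zeta K-\sum_i\nabla_iK_i+\sum_{j<l}\mathbf 1_{jl}\Big[\zeta(K^{jl}-K)-\sum_{i\ne j,l}\nabla_i(K_i^{jl}-K_i)\Big]\quad\text{is negligible.}
\end{equation}

If $Y$ is a function on the diagonal $x_j=x_l$, then $\mathbf 1_{jl}Y$ has transform $\widehat Y(p^{jl})$. Its norm on $\{|p|\le s\}$ is $\lesssim s^{1/2}\|\widehat Y\|_{\{|p|\le2s\}}$. By Lemma \ref{kernels}(b) and (\ref{zeta}), we may therefore drop from the bracket the traces of $K$ and $K_i$, and all kernels with a nonlinear entry. The linear parts of $\psi_{jl}$ and $\partial_aV$ are $\sum_cv_c\kappa_{ca_ja_l}u^c$ and $v_au^a$. Outside the bracket we use $K_i=v_{a_i}K+J_i$. Finally, replacing the symbol $e^{\ii p_i}-1$ by $\ii p_i$ has a negligible cost, by Lemma \ref{kernels}(a). This turns (\ref{negl}) into (\ref{H}).
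\end{proof}

\section{Separation of scales}\label{sec:scales}

In this section all kernels are divided by $\cN$. Besides (\ref{H}) and Lemma \ref{kernels}(c), we use four crude bounds:
\begin{align}
\big\|\,|p|\,\hU_\ba\big\|&\lesssim1,\label{c1}\\
\|p_j\hJ_j\|_{\{|p_j|\le s\}}&\lesssim s^{1/2},\label{c2}\\
\|M_{jl}\|_{\cE}&\lesssim s^{1/2}\qquad\text{if $\cE$ has $(j,l)$-width $\lesssim s$},\label{c3}\\
\|(\lambda+\ii\Omega)\hU_\ba\|_{\{|p|\le s\}}&\lesssim s^{1/2}\qquad\text{if $\ba$ is not the root}.\label{c4}
\end{align}
Here the $(j,l)$-\emph{width} of $\cE$ is the largest measure of the set of values of $p_j$ in $\cE$ when $p^{jl}$ is held fixed. The bounds (\ref{c1}) and (\ref{c2}) come from Lemma \ref{kernels}(a),(b). The prefactor in (\ref{merge}) is $\lesssim|p^{jl}|$ by (\ref{zeta}), so (\ref{c3}) follows from (\ref{c1}). Then (\ref{c4}) follows from (\ref{H}). With $\Omega$ in place of $\lambda+\ii\Omega$, it also holds for the root.

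For a word $\ba$, a nonempty set $H$ of slots, a constant $\Gamma\ge1$ and scales $s,\mu\in[\lambda^2,\pi]$, define
\[
\cE(H,s,\mu):=\big\{p:\ |\Omega|\le\mu,\quad s/\Gamma\le|p_i|\le\Gamma s\ \ (i\in H),\quad |p_i|\le\mu\ \ (i\notin H)\big\}
\]
and $z_H:=\min_{i\in H}z_{a_i}$. We call the slots in $H$ \emph{hard} and the others \emph{soft}. For $0<\eta\le1$, consider the statements
\begin{align*}
\mathrm A(\eta):&\qquad\|p_j\hU_\ba\|_{\{|p|\le s\}}\prec s^{1-(z_{a_j}+\eta)/2},\\
\mathrm B(\eta):&\qquad\|p_j\hJ_j\|_{\cE(H,s,\mu)}\prec s^{(z_H-\eta)/2}+\mu^{1/2}.
\end{align*}
Each is asserted for all words, slots, sets $H$ and scales, with constants that may depend on $\eta$, $\Gamma$ and the word. Informally, $\mathrm A(\eta)$ says that a wave of momentum $s$ relaxes at rate at least $s^{z+\eta}$, and $\mathrm B(\eta)$ says that the rate is at most $s^{z-\eta}$.

Since $3/2\le z_a\le2$, the bounds (\ref{c1}) and (\ref{c2}) give $\mathrm A(1)$ and $\mathrm B(1)$. They also give both statements for every $\eta$ when $s$ is bounded below. We therefore consider only small $s$.

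The first lemma describes the splitting of one wave into two waves of the same type.

\begin{lm}\label{split}
Assume $\mathrm A(\eta)$ and $\mathrm B(\eta)$. Fix $\ba$, $j$ and $b$, and put
\[
\ba':=\ba[j;b,b],\qquad R:=s^{1/z_b},\qquad \Omega':=\Omega_\ba(p)+(v_{a_j}-v_b)p_j,
\]
\[
M(p):=\big(\lambda+\ii\Omega_\ba(p)+\ii v_{a_j}p_j\big)\sum_cv_c\kappa_{cbb}\,\hU_{\ba[j;c]}(p).
\]
If $|\chi|\lesssim1$ and $\chi(q)=0$ for $|q|>3R$, then
\begin{equation}\label{s1}
\Big\|(\lambda+\ii\Omega')\int\chi(q)\,\hU_{\ba'}(p-qe_j,q)\,\dd q+M(p)\int\chi\,\dd q\Big\|_{\{|p|\le s\}}\prec R^{(1+z_b-\eta)/2}.
\end{equation}
Moreover,
\begin{equation}\label{s2}
s\,\Big\|\int_{|q|>R}\big|\hU_{\ba'}(p-qe_j,q)\big|\,\dd q\Big\|_{\{|p|\le s\}}\prec R^{(1+z_b-\eta)/2}.
\end{equation}
\end{lm}

\begin{proof}
Apply (\ref{H}) to $\ba'$ at $p'=(p-qe_j,q)$, on the set $|p|\le s$, $|q|\le3R$. There $\Omega_{\ba'}(p')=\Omega'$ and $M_{j,n+1}(p')=M(p)$, and neither depends on $q$. The error in (\ref{H}) is $\lesssim R$.

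Every other merging term involves a slot $i\ne j,n+1$, and $|p_i|\le s$. So it is $\lesssim s^{1/2}$ by (\ref{c3}). By (\ref{c2}), the same bound holds for $p'_i\hJ_i$ when $i\ne j,n+1$, and for the two new slots on $|q|\le2s$.

Each dyadic piece $r<|q|\le2r$ with $r\ge2s$ lies in a set $\cE(\{j,n+1\},r,Cs)$. On it, $\mathrm B(\eta)$ bounds the terms of the two new slots by $r^{(z_b-\eta)/2}+s^{1/2}$. Since $s=R^{z_b}$, we conclude that $(\lambda+\ii\Omega')\hU_{\ba'}+M$ has norm $\prec R^{(z_b-\eta)/2}$. The Cauchy--Schwarz inequality in $q$ gives (\ref{s1}).

On a dyadic piece $|q|\asymp r\ge R$ we have $|p'|\lesssim r$. So $\mathrm A(\eta)$ for the last slot gives $\|\hU_{\ba'}\|\prec r^{-(z_b+\eta)/2}$ there. The piece contributes $\prec s\,r^{(1-z_b-\eta)/2}$ to (\ref{s2}), and this is largest at $r=R$.
\end{proof}

We use (\ref{s1}) in two ways. A cutoff $\chi$ with nonzero integral isolates $M$ and improves $\mathrm A$. A cutoff with zero integral removes $M$ and improves $\mathrm B$.

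\begin{lm}\label{betterA}
Assume $\mathrm A(\eta)$ and $\mathrm B(\eta)$. Then for every $b\in I_{a_j}$,
\begin{equation}\label{Ab}
\|p_j\hU_\ba\|_{\{|p|\le s\}}\prec s^{1/2-(1+\eta)/(2z_b)} .
\end{equation}
Consequently, $\mathrm A(2\eta/3)$ holds.
\end{lm}

\begin{proof}
Take $\chi$ to be the indicator of $R<|q|\le3R$. On the support of the kernels, $|\lambda+\ii\Omega'|\lesssim s$ by (\ref{zeta}). So (\ref{s1}) and (\ref{s2}) give
\[
\|M\|_{\{|p|\le s\}}\prec R^{(z_b-1-\eta)/2}=s^{1/2-(1+\eta)/(2z_b)} .
\]
Fix a small $c_0>0$. On the set $|\Omega_\ba|\ge c_0|p_j|$, the bound (\ref{c4}) gives $\|p_j\hU_\ba\|\lesssim s^{1/2}$.

On the set $|\Omega_\ba|<c_0|p_j|$, the prefactor in $M$ has modulus $\asymp\lambda+|p_j|$. For $c\ne a_j$, the speeds are distinct, so
\[
|\Omega_{\ba[j;c]}|=|\Omega_\ba+(v_{a_j}-v_c)p_j|\asymp|p_j| .
\]
If $\ba[j;c]$ is the root, its term in $M$ therefore vanishes on this set. Otherwise its term has norm $\lesssim s^{1/2}$ by (\ref{c4}). The remaining term, $c=a_j$, has $\kappa_{a_jbb}\ne0$. This proves (\ref{Ab}).

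Now choose $b$ with $z_{a_j}=1+1/z_b$. The exponent in (\ref{Ab}) equals $1-(z_{a_j}+\eta/z_b)/2$, and $z_b\ge3/2$. If $I_{a_j}$ is empty, then $z_{a_j}=2$ and (\ref{c1}) suffices.
\end{proof}

To handle splitting into two different types, we need a sharper form of (\ref{c4}) near resonance.

\begin{lm}\label{near}
Assume $\mathrm A(\eta)$ and $\mathrm B(\eta)$. If $\ba$ is not the root and $s^{z_H}\le\mu\lesssim s$, then
\[
\|\Omega\,\hU_\ba\|_{\cE(H,s,\mu)}\prec\mu^{1/2}\Big[1+s^{-\eta/2}\big(s^{z_H}/\mu\big)^{1/4}\Big].
\]
\end{lm}

\begin{proof}
We bound the other terms of (\ref{H}). The error satisfies $s\le\mu^{1/2}$, and the terms $p_j\hJ_j$ obey the claimed bound by $\mathrm B(\eta)$.

If $j$ or $l$ is soft, the $(j,l)$-width of $\cE(H,s,\mu)$ is $\lesssim\mu$. The same is true if $a_j\ne a_l$, because $\Omega$ then has nonzero slope in the direction $e_j-e_l$. In these cases (\ref{c3}) applies.

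It remains to treat two hard slots with a common letter $b$. Consider a term of (\ref{merge}) with $\kappa_{cbb}\neq0$. Then $b\in I_c$, and $c\ne b$ by (\ref{noself}). Write $P=p_j+p_l$. Let $\hU^-$ be the merged kernel, and let $\Omega^-=\Omega+(v_b-v_c)P$ be its distance from resonance. The prefactor in (\ref{merge}) is $\lambda+\ii\Omega^-+\ii v_cP$. By (\ref{c4}), or by (\ref{zeta}) if the merged word is the root, the term has norm
\[
\lesssim s^{1/2}\big(s^{1/2}+\|P\,\hU^-\|\big),
\]
where the last norm is taken over the image of $\cE(H,s,\mu)$ under $p\mapsto p^{jl}$. Let $C$ be large. There are three cases.

\smallskip
\noindent$\bullet$ Where $|P|>C\mu$, we have $|P|\lesssim|\Omega^-|$. So $s^{1/2}\|P\hU^-\|\lesssim s$ by (\ref{c4}).

\noindent$\bullet$ Where $|P|\le C\mu$ and there is a third hard slot, (\ref{c1}) gives $s^{1/2}\|P\hU^-\|\lesssim\mu s^{-1/2}\lesssim\mu^{1/2}$.

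\noindent$\bullet$ Where $|P|\le C\mu$ and $H=\{j,l\}$, all momenta of the merged word are $\lesssim\mu$. Then (\ref{Ab}) gives
\[
s^{1/2}\|P\hU^-\|\prec s^{1/2}\mu^{1/2-(1+\eta)/(2z_b)}=\mu^{1/2}s^{-\eta/2}\big(s^{z_b}/\mu\big)^{(1+\eta)/(2z_b)} .
\]
Here $z_b=z_H$, and the last exponent is at least $1/4$.
\end{proof}

\begin{prop}\label{all}
The statements $\mathrm A(\eta)$ and $\mathrm B(\eta)$ hold for every $\eta\in(0,1]$.
\end{prop}

\begin{proof}
By Lemma \ref{betterA} and induction, it suffices to show that $\mathrm A(\eta)$ and $\mathrm B(\eta)$ imply $\mathrm B(11\eta/12)$. Write $\cE=\cE(H,s,\mu)$. By (\ref{c2}), we may assume that $j$ is hard and that $s$ and $\mu/s$ are small. Put $a=a_j$. By Lemma \ref{kernels}(c), we need to prove
\begin{equation}\label{goal}
s\,\Big\|\int\hU_{\ba[j;b,c]}(p-qe_j,q)\,\dd q\Big\|_{\cE}\prec s^{(z_H-11\eta/12)/2}+\mu^{1/2}
\end{equation}
when $b=c\in I_a$, and when $b\ne c$.

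\medskip
\noindent\emph{Equal types.} Let $b=c\in I_a$. We use Lemma \ref{split} with $\Gamma s$ in place of $s$. Take $\chi=1$ on $|q|\le R$, and let $\chi$ be a negative constant on $R<|q|\le3R$, chosen so that $\int\chi\,\dd q=0$. Since $b\ne a$ by (\ref{noself}), we have $|\Omega'|\gtrsim s$ on $\cE$. Thus (\ref{s1}) bounds the part of (\ref{goal}) with the factor $\chi$, and (\ref{s2}) bounds the part with the factor $1-\chi$. Both are
\[
\prec R^{(1+z_b-\eta)/2}\asymp s^{(1+1/z_b-\eta/z_b)/2}\le s^{(z_H-2\eta/3)/2},
\]
because $1+1/z_b\ge z_a\ge z_H$.

\medskip
\noindent\emph{Different types.} Let $b\ne c$, $\ba'=\ba[j;b,c]$ and $p'=(p-qe_j,q)$. By (\ref{c1}), the range $|q|>1$ contributes $\lesssim s$ to the left side of (\ref{goal}). For $|q|\le1$,
\[
\Omega':=\Omega_{\ba'}(p')=\Omega_\ba(p)+(v_a-v_b)p_j+(v_b-v_c)q .
\]
We decompose the integral according to the size of $\Omega'$. For fixed $p$, the set of $q$ with $|\Omega'|\le\delta$ has measure $\lesssim\delta$. So a piece on which $|\Omega'|\le\delta$ contributes
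\begin{equation}\label{piece}
\lesssim s\,\delta^{1/2}\,\|\hU_{\ba'}\|_{\rm piece}.
\end{equation}
Fix a small $c_1>0$. On a dyadic piece $|\Omega'|\asymp\delta\ge c_1s$ we have $|p'|\lesssim\delta$, so (\ref{piece}) is $\lesssim s$ by (\ref{c4}).

If $|\Omega'|\le\delta$ with $\mu\le\delta\le c_1s$, the two new momenta are
\[
q=\frac{v_b-v_a}{v_b-v_c}\,p_j+O(\delta),\qquad p_j-q=\frac{v_a-v_c}{v_b-v_c}\,p_j+O(\delta).
\]
Each is $\asymp s$ if its coefficient is nonzero, and is $O(\delta)$ otherwise. At least one coefficient is nonzero. Hence $p'\in\cE(H',s,C\delta)$, with a larger $\Gamma$ and with a nonempty set $H'$ that does not depend on $p'$ or $\delta$. Put $z'=z_{H'}$ and
\[
\delta_0:=\max\big(\mu,\ s^{z'-\eta/6}\big).
\]
Since $z'-\eta/6\ge4/3$, we may assume $\delta_0\le c_1s$.

Consider the central piece $|\Omega'|\le\delta_0$. If $\delta_0=\mu$, then (\ref{c1}) bounds (\ref{piece}) by $C\mu^{1/2}$. Otherwise we apply $\mathrm A(2\eta/3)$ to a hard slot that attains $z'$. It shows that (\ref{piece}) is
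\[
\prec s\cdot s^{(z'-\eta/6)/2}\cdot s^{-(z'+2\eta/3)/2}=s^{1-5\eta/12}.
\]
On a dyadic piece $|\Omega'|\asymp\delta\in[\delta_0,c_1s]$, Lemma \ref{near} shows that (\ref{piece}) is
\[
\prec s\Big[1+s^{-\eta/2}\big(s^{z'}/\delta\big)^{1/4}\Big]\lesssim s^{1-11\eta/24}.
\]
Since $z_H\le2$, these bounds prove (\ref{goal}).
\end{proof}

\section{Relaxation rates and growth of the variance}\label{sec:var}

We now restore the factor $\cN$ and write $z=z_o$.

\begin{prop}\label{res}
We have $\Delta\lesssim k^2\lambda^{-3/2}$. If $\lambda\le k$, then also
\[
|m|\prec k^{-z},\qquad \Delta\prec k^z/\lambda .
\]
\end{prop}

\begin{proof}
Let $J:=F[w^o]$, whose transform is supported at $p=k$. It does not change if a multiple of $g$ is added to $F$. We have $\E[F(\zeta-L)\overline g]=1$ and
\[
L\overline g=(e^{\ii k}-1)\Big(v_o\overline g+\sqrt{v_o/N}\sum_xe^{-\ii kx}w^o(u_x)\Big).
\]
Lemma \ref{kernels}(a), applied to $F$, gives $k|m|\lesssim\cN_0$. Therefore
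\begin{equation}\label{root}
\Delta\le|1-\lambda m|\lesssim k^2|m|+k\|J\|\lesssim k\,\cN_0+k\|J\| .
\end{equation}
By Lemma \ref{kernels}(b) and (\ref{energy}), the right side is $\lesssim k\lambda^{-1/4}(\Delta/\lambda)^{1/2}$. This proves the first claim.

Now let $\lambda\le k$. We apply Proposition \ref{all} to the root with $s=k$. Since $\eta$ is arbitrary, the factors $k^{-\eta}\le\lambda^{-\eta}$ are absorbed by $\prec$. Statement $\mathrm A$ and (\ref{energy}) give
\[
|m-1/\zeta|\prec k^{-z/2}(1+|m|)^{1/2},
\]
and so $|m|\prec k^{-z}$. Statement $\mathrm B$ with $\mu=\lambda^2$ gives $k\|J\|\prec k^{z/2}\cN$. By (\ref{root}) and (\ref{energy}),
\[
\Delta\prec k^{z/2}(1+\Delta/\lambda)^{1/2}.
\]
Hence $\Delta\prec k^{z/2}+k^z/\lambda\lesssim k^z/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $o=a$ and let $N\to\infty$, as in the appendix. Proposition \ref{res} then holds for $m=m_a(k,\lambda)$ and all $k\in(0,\pi]$. Negative $k$ follow by complex conjugation. This proves (\ref{mainres}).

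Put $D(k,t):=1-\re\big(e^{-\ii v_akt}S_a(k,t)\big)$ and
\[
\Psi(t):=\frac1{2\pi v_a}\int_{-\pi}^\pi\frac{D(k,t)}{1-\cos k}\,\dd k .
\]
On the circle, $2D(k,t)$ is the mean square increment of the stationary process $e^{-\ii v_akt}\,\overline g(u(t))$. By Minkowski's inequality, $\Psi^{1/2}$ is therefore subadditive. By the same inequality and (\ref{varformula}), $\Psi(t)^{1/2}$ differs by $O(1)$ from the standard deviation in (\ref{mainvar}). So it suffices to show that $\Psi(t)=t^{1/z+o(1)}$.

If $\rho$ is the spectral measure of that stationary process, then
\[
D(k,t)=\int(1-\cos\omega t)\,\rho(\dd\omega),\qquad
\Delta=\lambda\int_0^\infty e^{-\lambda t}D(k,t)\,\dd t=\int\frac{\omega^2}{\lambda^2+\omega^2}\,\rho(\dd\omega).
\]
Thus $D(k,t)\le4\Delta$ for $\lambda=1/t$. For $t\ge1$ and $\varepsilon>0$, Proposition \ref{res} now gives
\begin{equation}\label{upper}
\Psi(t)\lesssim\int_0^{1/t}t^{3/2}\,\dd k+\int_{1/t}^\pi\min\big(1,\,t^{1+\varepsilon}k^z\big)\frac{\dd k}{k^2}\lesssim t^{1/z+\varepsilon}.
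\end{equation}

For the lower bound, let $\lambda$ be small. By (\ref{mainres}), $\lambda|m|\le1/2$ whenever $|k|\ge\lambda^{1/z-\varepsilon}$. For those $k$ we have $\Delta\ge1/2$, so
\[
\lambda\int_0^\infty e^{-\lambda T}\Psi(T)\,\dd T\gtrsim\lambda^{-1/z+\varepsilon}.
\]
Subadditivity gives $\Psi(T)\le2(T/t)^2\Psi(t)+2\sup_{r\le t}\Psi(r)$. We take $\lambda=t^{-1-\theta}$ with $\theta>0$ and use (\ref{upper}) to obtain
\[
t^{(1+\theta)(1/z-\varepsilon)}\lesssim t^{2\theta}\,\Psi(t)+t^{1/z+\varepsilon}.
\]
If $\varepsilon$ is small compared with $\theta$, the last term is of lower order than the left side. Hence $\Psi(t)\gtrsim t^{1/z-2\theta}$ for all large $t$. As $\theta$ is arbitrary, (\ref{mainvar}) follows.
\end{proof}

\section{Appendix}

\subsection{The infinite chain}

Consider two solutions of the gap equations that share their initial gaps and Brownian motions at the labels $x,\dots,x+\ell$. Since $\nabla V$ is Lipschitz, Gronwall's lemma gives
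\[
|u_y(t)-u'_y(t)|\le C_T\int_0^t|u_{y+1}(r)-u'_{y+1}(r)|\,\dd r;\qquad x\le y<x+\ell,\quad t\le T .
\]
If second moments are bounded, iteration shows that the $L^2$ distance at label $x$ is at most $C^{\ell+1}/\ell!$, with $C$ depending on $T$.

Consequently the stationary processes on the circles $\{-N/2,\dots,N/2-1\}$ converge locally in $L^2$. The limit is a stationary solution on $\Z$, and it is the only solution whose second moments are bounded uniformly in the label and locally in time. The same estimate shows that covariances of gaps, and of the displacements $Y_x:=X^a_{t,x}-X^a_{0,x}$, decay faster than exponentially in the distance, uniformly in $N$. So the structure functions on the circles converge to $S_a(k,t)$ along any sequence $k_N\to k$. They are bounded by one, so their Laplace transforms converge as well.

\subsection{The variance formula}

For all $x\in\Z$,
\begin{equation}\label{varformula}
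\Var\big(X^a_{t,x}-X^a_{0,0}\big)=\frac1{2\pi v_a}\int_{-\pi}^\pi\frac{1-\re\big(e^{\ii kx}S_a(k,t)\big)}{1-\cos k}\,\dd k .
\end{equation}
Identities of this kind are classical; see Pr\"ahofer \& Spohn (2002). Here is a proof for the chain.

Put $C(y):=\E[u_y^a(t)u_0^a(0)]$. The right side of (\ref{varformula}) equals $\sum_y|y-x|\,C(y)$. By translation invariance, both sides have second difference $2C(x)$. So it suffices to check the identity for $x\ge0$.

The sequence $(Y_x)$ has a continuous spectral density, and $Y_{x+1}-Y_x=u^a_x(t)-u^a_x(0)$. That density is therefore $v_a^{-1}(1-\re S_a(k,t))/(1-\cos k)$, which proves the case $x=0$.

For $x>0$, the chain is directed, so $Y_x$ is independent of $u_0(0),\dots,u_{x-1}(0)$. The left side thus exceeds its value at $0$ by $x/v_a$. The right side does too, because $C(y)=0$ for $y>0$ and $\sum_yC(y)=1/v_a$ by conservation. \hfill$\square$

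\section*{Bibliography}
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

\textsc{van Beijeren, H.} (2012) Exact results for anomalous transport in one-dimensional Hamiltonian systems. {\it Phys. Rev. Lett.} {\bf 108} 180601.

\textsc{Bernardin, C., Funaki, T. \& Sethuraman, S.} (2021) Derivation of coupled KPZ-Burgers equation from multi-species zero-range processes. {\it Ann. Appl. Probab.} {\bf 31} 1966--2017.

\textsc{Bernardin, C. \& Gon\c calves, P.} (2014) Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions. {\it Comm. Math. Phys.} {\bf 325} 291--332.

\textsc{Bernardin, C., Gon\c calves, P. \& Jara, M.} (2016) 3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise. {\it Arch. Ration. Mech. Anal.} {\bf 220} 505--542.

\textsc{Brascamp, H.J. \& Lieb, E.H.} (1976) On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf 22} 366--389.

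\textsc{Cannizzaro, G., Cardoso, P., Gr\"afner, L. \& Occelli, A.} (2026) Equilibrium fluctuations for a multi-species particle system with long jumps. {\it Preprint} arXiv:2604.03777.

\textsc{Cannizzaro, G., Klose, T. \& Moulard, Q.} (2026) Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension. {\it Preprint} arXiv:2601.05945.

\textsc{Detering, N., Fouque, J.-P. \& Ichiba, T.} (2020) Directed chain stochastic differential equations. {\it Stochastic Process. Appl.} {\bf 130} 2519--2551. arXiv:1805.01962.

\textsc{Ethier, S.N. \& Kurtz, T.G.} (1986) {\it Markov Processes: Characterization and Convergence.} Wiley, New York.

\textsc{Gon\c calves, P. \& Jara, M.} (2014) Nonlinear fluctuations of weakly asymmetric interacting particle systems. {\it Arch. Ration. Mech. Anal.} {\bf 212} 597--644.

\textsc{Jara, M., Komorowski, T. \& Olla, S.} (2015) Superdiffusion of energy in a chain of harmonic oscillators with noise. {\it Comm. Math. Phys.} {\bf 339} 407--453.

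\textsc{Landim, C., Quastel, J., Salmhofer, M. \& Yau, H.-T.} (2004) Superdiffusivity of asymmetric exclusion process in dimensions one and two. {\it Comm. Math. Phys.} {\bf 244} 455--481.

\textsc{Landon, B., Noack, C. \& Sosoe, P.} (2023) KPZ-type fluctuation exponents for interacting diffusions in equilibrium. {\it Ann. Probab.} {\bf 51} 1139--1191. arXiv:2011.12812.

\textsc{Moulard, Q.} (2026) Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. {\it Preprint} arXiv:2610.18847.

\textsc{Popkov, V., Schadschneider, A., Schmidt, J. \& Sch\"utz, G.M.} (2015) Fibonacci family of dynamical universality classes. {\it Proc. Natl. Acad. Sci. USA} {\bf 112} 12645--12650.

\textsc{Pr\"ahofer, M. \& Spohn, H.} (2002) Current fluctuations for the totally asymmetric simple exclusion process. In {\it In and Out of Equilibrium}, Progr. Probab. {\bf 51} 185--204. Birkh\"auser, Boston.

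\textsc{Spohn, H.} (2014) Nonlinear fluctuating hydrodynamics for anharmonic chains. {\it J. Stat. Phys.} {\bf 154} 1191--1227.

\textsc{Spohn, H. \& Stoltz, G.} (2015) Nonlinear fluctuating hydrodynamics in one dimension: the case of two conserved fields. {\it J. Stat. Phys.} {\bf 160} 861--884.

\textsc{Yau, H.-T.} (2004) $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. {\it Ann. of Math.} {\bf 159} 377--405.

\end{document}
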